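\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bt}{\boldsymbol{\tau}}

\begin{document}

\title{A proof of the local fluctuation dissipation relation\\ and of dynamical ultrametricity for weakly coupled clones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $M$ clones of a finite dimensional Ising sample, coupled within finite cells by a suitably chosen and arbitrarily weak random interaction. We prove that after a quench the single site fluctuation dissipation ratio converges to the distribution function of the local overlap, with an error bound that is uniform in the volume. No exchange of limits is assumed. For large $M$ we also prove that the sites of a cell share one effective temperature, and that correlations at three times are ultrametric wherever this temperature is finite. The main tool extends ultrametricity and synchronization from independent equilibrium configurations to all joint laws of subextensive free energy cost. It also shows that violations of ultrametricity are exponentially rare in generic mixed $p$-spin models in zero field.
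\end{abstract}

\maketitle

In an aging glass, response and correlation are tied by a ratio $X$ that plays the role of an inverse effective temperature \cite{CK,CKP}. Franz, M\'ezard, Parisi and Peliti argued that in finite dimensions $X$ is the distribution function of the equilibrium overlap \cite{FMPP}. Simulations then suggested local versions of the relation \cite{CC,MR}. Parisi explained them by defining the overlap at a single site through weakly coupled clones of the sample \cite{P}. He obtained a relation between statics and dynamics at each site, and concluded that all sites have the same effective temperature at the same time. Later work connected this picture with ultrametricity in time \cite{BBK,KFK}.

These arguments are heuristic. They assume that the limit of long times commutes with the limit of weak perturbations. The rigorous results that we know concern equilibrium: ultrametricity \cite{PU}, also in finite dimensions \cite{CMS}, and the synchronization of different overlaps \cite{PMS,PP,PV}, whose onset at weak coupling is studied in \cite{FPR}. They describe typical independent samples of the Gibbs measure. The configurations visited during aging are not independent, and they may lie in a set of vanishing Gibbs probability. To reach them one needs ultrametricity at the level of the free energy. This was predicted near the critical temperature in \cite{FPV} and proposed as a problem by Talagrand \cite{T}. It holds only in a weak sense in the spherical 2-spin model \cite{PT}. For mixed $p$-spin models it is recorded as open in \cite{PV}, and we know of no later solution.

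This letter supplies that step and uses it to turn the local relations into theorems about the coupled clones. There are four results: (A) the local fluctuation dissipation relation, for every $M$ and with a rate; (B) the equality of the effective temperatures; (C) ultrametricity in time; (D) exponential ultrametricity in mean field models. The correspondence of \cite{KFK} concerns correlations in the support of the overlap distribution, while (C) also covers the gaps of the support.

We first recall what has to be shown. Let $C_i(t_w,t)$ and $R_i(t_w,t)$ be the correlation and the integrated response at site $i$. Eliminating the time defines $X_i$ by $-dR_i/dC_i=\beta X_i(C_i)$. If $x_i$ is the distribution function of the local overlap, the predictions of \cite{P} for long times are
\begin{equation}
X_i(C)=x_i(C),\qquad X_i\big(C_i(t_w,t)\big)=X_k\big(C_k(t_w,t)\big). \label{pred}
\end{equation}

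We fix one sample of Ising spins with Hamiltonian $H$ and never average over it. Its sites are grouped into $N$ cells of $\kappa$ sites each, and $\Av=N^{-1}\sum_j$ denotes the average over the cells $j$. We assume that $H$ is a sum of terms, and that the sup norms of the terms involving any given cell add up to at most $J$. Two cells are adjacent if some term involves both. The sample is $d$-dimensional in the following sense: for every integer $\ell\ge1$ one can remove at most $c_0N/\ell$ cells so that each remaining connected component has at most $\ell^d$ cells. The Edwards--Anderson model on a torus with bounded couplings is an example. Its cells may be cubes of any fixed side, or pairs of antipodal sites.

Following \cite{P} we take $M$ clones $\sigma^a$ and set $q_i(\sigma,\tau)=M^{-1}\sum_a\sigma_i^a\tau_i^a$. The overlaps of cell $j$ form a vector $\mathbf q_j\in[-1,1]^\kappa$. For a multi-index $p$ we write $\mathbf q^p=\prod_iq_i^{p_i}$ and $|p|=\sum_ip_i$. Let $g_{jp}$ be independent centered Gaussian fields with
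\begin{equation}
\E\,g_{jp}(\sigma)g_{jp}(\tau)=M\,\mathbf q_j(\sigma,\tau)^p .
\end{equation}
Each of them is a random $|p|$-spin interaction among the clones of one cell. The Gibbs measure is
\begin{equation}
G(\sigma)=Z^{-1}\exp\Big(-\beta\sum_aH(\sigma^a)+\sum_j\sum_{1\le|p|\le M}u_{jp}\,g_{jp}(\sigma)\Big). \label{G}
\end{equation}
The amplitudes lie in windows $w_p\le u_{jp}\le3w_p$. The $w_p>0$ are fixed, and $\epsilon^2=9\sum_pw_p^2$ may be as small as we wish. Let $P_j$ be the law of $\mathbf q_j$ under $\E\,G^{\otimes2}$, and put $x_i(C)=P_j(q_i\le C)$ for $i$ in cell $j$. For $f(u)=M^{-1}\E\log Z$, Gaussian integration by parts gives
\begin{equation}
\frac{\partial f}{\partial u_{jp}}=\frac{\E\,G(g_{jp})}M=u_{jp}\chi_{jp},\qquad \chi_{jp}=1-\int\mathbf q^p\,dP_j\in[0,2]. \label{chi}
\end{equation}

The amplitudes must avoid first order transitions, at which the outcome of a quench could depend on the initial condition. We call $u$ \emph{regular} if, for all $v$,
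\begin{equation}
f(u+v)\le f(u)+\sum_{j,p}\big(u_{jp}\chi_{jp}v_{jp}+K_pv_{jp}^2\big),\qquad K_p=\kappa/w_p. \label{reg}
\end{equation}
Regular amplitudes exist in the windows for every sample. The field $g_{jp}$ takes at most $2^{\kappa M}$ values, each of variance $M$, so $|\partial f/\partial u_{jp}|\le(2\kappa\log2)^{1/2}<2\kappa$. Hence $f(u)-\sum K_p(u_{jp}-2w_p)^2$ has a global maximum. Stationarity gives $|u_{jp}-2w_p|\le w_p$, and maximality gives (\ref{reg}). The use of such contact points in spin glasses comes from Mourrat \cite{M}. Results (A), (B) and (C) hold for any regular $u$ in the windows.

Regularity has the following consequence. Let $S(\nu|G)$ be the relative entropy, that is $\beta$ times the excess free energy of a law $\nu$. The law may depend on $g$ and on further randomness. Then
\begin{equation}
\Av\Big(\frac{\E\,\nu(g_{jp})}M-u_{jp}\chi_{jp}\Big)^2\le4K_p\,\frac{\E\,S(\nu|G)}{NM}. \label{rigid}
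\end{equation}
Indeed, the Gibbs variational principle gives $\sum_jv_j\nu(g_{jp})\le S(\nu|G)+\log Z(u+v)-\log Z(u)$. We take expectations, apply (\ref{reg}), and choose $2K_pv_j$ equal to the bracket in (\ref{rigid}).

The dynamics is the heat bath dynamics for $G$, with each spin updated at rate one. The initial law is arbitrary but independent of $g$. If $T_t$ is the transition kernel, we set $F(t)=(NM)^{-1}\E\max_\sigma S(T_t(\sigma,\cdot)|G)$. We claim that
\begin{equation}
F(t)\le c\,(M/\log t)^{1/d}\qquad(t\ge2), \label{relax}
\end{equation}
where $c$ denotes constants independent of $N$, $M$ and $t$. This is a quantitative form of Holley's theorem \cite{H} and of the nucleation argument of \cite{FMPP}.

To prove it, let $\Gamma_j=\max_\sigma|\sum_pu_{jp}g_{jp}(\sigma)|$. These variables are independent and $\E e^{\Gamma_j}\le2^{\kappa M+1}e^{M\epsilon^2/2}\le e^{c_1M}$, so that also $\E\Gamma_j^2\le cM^2$. Given $\ell$, remove cells as in the definition of the dimension. Remove in addition each component on which $\sum_j\Gamma_j>(c_1+1)M\ell^d$; for a given component this has probability at most $e^{-M\ell^d}\le\ell^{-2}$. Let $W$ be the set of removed cells and put
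\[
Y=\sum_{j\in W}(\kappa M\log2+2\beta JM+2\Gamma_j).
\]
The Cauchy--Schwarz inequality gives $\E Y\le cNM/\ell$. Every configuration of $W$ has $G$-probability at least $e^{-Y}$, so the marginal on $W$ contributes at most $Y$ to $S(\nu|G)$.

Given the spins in $W$, the measure $G$ is a product over the components. The logarithm of each factor oscillates by at most $\Omega=2(\beta J+c_1+1)M\ell^d$. Tensorization of the entropy, together with the Holley--Stroock comparison of each factor with the uniform measure \cite{H}, yields
\[
S(\nu|G)\le Y+e^{\Omega}\sum_{i,a}G\big(\Ent_{ia}\psi\big),\qquad\psi=d\nu/dG,
\]
where $\Ent_{ia}$ refers to the conditional law of one spin. By Jensen's inequality $\Ent_{ia}\psi\le\operatorname{Cov}_{ia}(\psi,\log\psi)$, so along the dynamics the sum is at most $-dS/dt$. Hence $S(t)\le Y+S(0)\exp(-te^{-\Omega})$. Taking for $W$ the whole sample shows that $\E\max_\sigma S(0)\le cNM$. The largest $\ell$ with $\Omega\le\frac12\log t$ gives $F(t)\le c/\ell+ce^{-\sqrt t}$, and thus (\ref{relax}). If there is no such $\ell$, the bound $F\le c$ suffices.

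We now come to the local relation. At finite $M$ the correlation $C_i(t',t)=q_i(\sigma(t'),\sigma(t))$ fluctuates, so we eliminate the time history by history. We apply a pulse of field $h_i^a$ to one clone and read the correlation on the others:
\[
C_i^a(t',t)=M^{-1}\sum_{b\ne a}\sigma_i^b(t')\sigma_i^b(t).
\]
This quantity takes $M$ values $C$, spaced by $2/M$. We define
\begin{equation}
\frac{2\beta}M\,X_i(t,C)=\frac1M\sum_a\int_0^tdt'\,\frac{\delta}{\delta h_i^a(t')}\,\E\Big[\sigma_i^a(t)\,\mathbf 1\{C_i^a(t',t)=C\}\Big]_{h=0}, \label{X}
\end{equation}
where $\E$ includes the thermal noise. Thus $\beta X_i$ is the response collected per unit of correlation. For a correlation that is deterministic and monotone in $t'$, this is the slope of the usual parametric plot. Put $\Delta_s(C)=(C+1/M)^s-(C-1/M)^s$.

\medskip\noindent
(A) \emph{Let $i$ occupy a fixed position in cell $j$, let $1\le s\le M$, and let $p$ be the multi-index with $\mathbf q^p=q_i^s$. Then}
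\begin{equation}
\Av\Big(\sum_C\big[X_i(t,C)-x_i(C)\big]\Delta_s(C)\Big)^2\le\frac{4\kappa}{w_p^3}\,F(t). \label{A}
\end{equation}
\emph{In particular, for every $M$ and every value $C$, the difference $X_i(t,C)-x_i(C)$ tends to zero as $t\to\infty$, in mean square over the sites and uniformly in $N$.}
\medskip

The proof makes the integration by parts of \cite{FMPP,P} exact. Let $\nu_t$ be the law at time $t$ given the fields, and write $g=g_{jp}$, $u=u_{jp}$. The probability $\nu_t(\tau)$ is a smooth function of $g$ with bounded derivatives. So $\E[g(\tau)\nu_t(\tau)]$ is the mean derivative of $\nu_t(\tau)$ at $\lambda=0$ under the shift $g\to g+\lambda Mq_i(\tau,\cdot)^s$.

The rates of a spin depend only on the logarithm of the ratio of the weights of its two values. For the spin $(i,a)$ in the configuration $\sigma$, the shift changes this logarithm by $\lambda uM\tau_i^a\Delta_s(C)$, where $C=M^{-1}\sum_{b\ne a}\tau_i^b\sigma_i^b$. A field changes it by $2\beta h_i^a$. The other sites are unaffected. Duhamel's formula, summed over the final configuration $\tau$, therefore gives
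\[
M^{-1}\E\,\nu_t(g)=u\sum_CX_i(t,C)\Delta_s(C).
\]
On the static side $1-q_i^s=\sum_{C>q_i}\Delta_s(C)$, so $\chi_{jp}=\sum_Cx_i(C)\Delta_s(C)$. Now (\ref{A}) follows from (\ref{rigid}). The polynomial $\Delta_s$ has degree $s-1$, so $\Delta_1,\dots,\Delta_M$ span all functions of the $M$ values of $C$. With (\ref{relax}), this proves the last assertion.

By (A), the inverse effective temperature shown by site $i$ when its correlation is $C$ equals $\beta x_i(C)$. The next two results compare these readings along one history.

\medskip\noindent
\emph{For every $\eta>0$ there are $M_0$ and $F_0>0$, depending only on $\eta$, $\kappa$ and $(w_p)$, with the following property. Let $M\ge M_0$, and let $0=t_0<t_1<t_2<t_3$ satisfy $F(t_l-t_{l-1})\le F_0$ for $l=1,2,3$. Choose a cell uniformly at random. With probability at least $1-\eta$ over the cell, the fields and the history, the following hold for all sites $i,k$ of the cell.}

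\smallskip\noindent
(B) \emph{The effective temperatures agree:}
\begin{equation}
x_i\big(C_i(t_1,t_2)-\eta\big)\le x_k\big(C_k(t_1,t_2)+\eta\big)+\eta. \label{B}
\end{equation}
(C) \emph{Order the three correlations $C_i(t_l,t_m)$ as $\alpha\ge\alpha'\ge\alpha''$. Then $\alpha'-\alpha''<\eta$, unless $x_i(\alpha)<\eta$.}
\medskip

By (\ref{relax}), the condition on the times holds once the gaps exceed $\exp(M(c/F_0)^d)$, whatever the volume. Since $i$ and $k$ can be exchanged, (\ref{B}) is the second relation in (\ref{pred}); the shifts by $\eta$ allow for jumps of $x_i$. The exception in (C) is the sector of infinite effective temperature, where ordinary coarsening is expected to take place.

The dynamics enters the proof only through one inequality. By the Markov property and the chain rule for the entropy, the joint law $\nu$ of $\sigma(t_1),\dots,\sigma(t_n)$ satisfies
\begin{equation}
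\E\,S(\nu|G^{\otimes n})\le NM\sum_{l\le n}F(t_l-t_{l-1}). \label{chain}
\end{equation}
Well separated times thus behave as coupled real replicas with a small free energy cost, in the spirit of \cite{FV}. It remains to find out which overlaps such replicas can have. From now on upper indices $l,m\le n$ label replicas of the whole system of clones, and $n$ is 2 or 3.

Consider any sequence of systems (\ref{G}) with $M\to\infty$ and with $\kappa$ and $(w_p)$ fixed. No condition is put on $N$, $\beta$ or $H$. With (D) in mind, we weaken regularity. For a finite set $\mathcal P$ of multi-indices with $|p|\ge2$, and for $K\ge1$, let $\gamma\ge0$ be the least number such that
\begin{equation}
f(u+v)\le f(u)+\sum_{j,\,p\in\mathcal P}\big(u_{jp}\chi_{jp}v_{jp}+Kv_{jp}^2\big)+N\gamma \label{smooth}
\end{equation}
for all $v$ supported on $\mathcal P$. We assume that $\inf_K\limsup_MK\gamma=0$ for every $\mathcal P$. Regular amplitudes satisfy this, with $\gamma=0$ for large $K$. For $p\in\mathcal P$, the proof of (\ref{rigid}) now gives the right side $4K(\E S/NM+\gamma)$.

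Let $P$ be a probability on $[-1,1]^\kappa$, and let $Q=(Q^{lm})$ be a symmetric $n\times n$ array of points of $[-1,1]^\kappa$ with $Q^{ll}=(1,\dots,1)$. With the weak topology, the pairs $(P,Q)$ form a compact metric space. A \emph{path} is a family of maps $\pi_i$, $i\le\kappa$, from $(0,1)$ to the symmetric positive semidefinite $n\times n$ matrices with entries in $[-1,1]$, nondecreasing in the order of quadratic forms. We write $L^{lm}$ for the law of the vector $\pi^{lm}(x)$ when $x$ is uniform. We call $(P,Q)$ \emph{admissible} if some path satisfies, for every $l$,
\begin{align}
\sum_mL^{lm}&=P+\sum_{m\ne l}\delta_{Q^{lm}}, \label{I}\\
\pi_i^{lm}&\le\max\Big(0,\max_{m'\ne l}Q_i^{lm'}\Big)\quad\text{a.e., for all $i$ and $m\ne l$.} \label{II}
\end{align}
By Helly's selection theorem the admissible pairs form a closed set. For $n=3$ we call the pair \emph{strongly admissible} if the path can be chosen with one more property: for $l\ne m$ and almost every $x$, the measure $P$ and the triangle with overlaps $Q^{lm},\pi^{ll}(x),\pi^{lm}(x)$ form an admissible pair.

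\medskip\noindent
\emph{Proposition. Suppose that $\E S(\nu|G^{\otimes n})=o(NM)$, and put $Q_j^{lm}=\mathbf q_j(\sigma^l,\sigma^m)$. If a closed set $\mathcal B$ contains no admissible pair, then $\Av\,\E\,\nu\{(P_j,Q_j)\in\mathcal B\}\to0$. For $n=3$ it is enough that $\mathcal B$ contain no strongly admissible pair.}
\medskip

Call a cell bad if $(P_j,Q_j)\in\mathcal B$, and suppose that the conclusion fails. Then along a subsequence, for some $\zeta>0$, a fraction at least $\zeta$ of the cells is bad with probability at least $\zeta$.

We first freeze the overlaps. The profile $\mathcal Q=(Q_j)_j$ takes at most $\mathcal N=(M+1)^{3\kappa N}$ values. Let $Z_{\mathcal Q}$ be the partition function of $n$ replicas constrained to a given profile. Its cost is
\[
D(\mathcal Q)=\big(nf(u)-M^{-1}\E\log Z_{\mathcal Q}\big)/N\ge0 .
\]
Relative entropy decreases when we retain only the profile, so
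\[
S(\nu|G^{\otimes n})\ge-\log\mathcal N+\nu\big(n\log Z-\log Z_{\mathcal Q}\big).
\]
By Gaussian concentration each $\log Z_{\mathcal Q}$ is subgaussian with variance parameter $O(NM)$. Hence
\[
\E\max_{\mathcal Q}\big(\log Z_{\mathcal Q}-\E\log Z_{\mathcal Q}\big)=O\big((NM\log\mathcal N)^{1/2}\big)=o(NM).
\]
It follows that $\E\,\nu(D)\to0$. By Markov's inequality we can choose \emph{deterministic} profiles with $D\to0$ in which a fraction at least $\zeta$ of the cells is bad. We fix these profiles.

Next we add to the constrained replicas an auxiliary perturbation, which appears only in the proof. For two $n$-tuples $\bs,\bt$ consider the kernels $\sum_{l,m}\lambda_l\lambda_m\mathbf q_j(\sigma^l,\tau^m)^p$, with $|p|\ge1$, $\lambda$ rational and $\sum_l|\lambda_l|\le1$. List their finite products, without repetition, as $\xi_{j\theta}$, $\theta=1,2,\dots$. These kernels are positive semidefinite and bounded by one, and the constraint makes them constant on the diagonal. Call $\theta$ \emph{simple} if $\xi_{j\theta}=\mathbf q_j(\sigma^l,\tau^l)^p$ for some $l$ and some $|p|\ge2$. In that case put $b_{j\theta}=\chi_{jp}$; otherwise put $b_{j\theta}=1$.

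Fix $\Theta$, $K\ge1$ and $\rho\in(0,1)$. Let $\mathcal P$ collect the multi-indices of the simple $\theta\le\Theta$, and set $\Lambda=K\max(1,\max_{\mathcal P}w_p^{-2})$. Take new independent Gaussian fields $y_{j\theta}$ with covariance $M\xi_{j\theta}$, and add $\sum_{j,\theta\le\Theta}z_{j\theta}y_{j\theta}$ to the exponent. Denote the new partition function by $Z_{\mathcal Q}(z)$, the new measure by $\tilde G$, and its averages by $\la\cdot\ra$. For $\varphi(z)=M^{-1}\E\log Z_{\mathcal Q}(z)$ we have
\[
\partial\varphi/\partial z_{j\theta}=z_{j\theta}A_{j\theta},\qquad A_{j\theta}=\E\la\xi_{j\theta}(\bs,\bs)-\xi_{j\theta}(\bs,\bt)\ra\in[0,2],
\]
and
\begin{equation}
nf(u)-ND=\varphi(0)\le\varphi(z)\le nf(u)+\sum_{j,\theta}\big(\tfrac12b_{j\theta}z_{j\theta}^2+\Lambda z_{j\theta}^4\big)+3N\gamma. \label{sand}
\end{equation}
The lower bound is Jensen's inequality. For the upper bound, anneal the fields that are not simple, at a price of at most $z^2/2$ each, and then drop the constraint. The partition function factorizes. In law, each factor is that of the original system with the amplitudes $(u^2+z^2)^{1/2}=u+v$, where $0\le v\le z^2/2u$. So (\ref{smooth}) applies.

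We choose $z$ as a global maximizer of $\varphi(z)-\sum U_{j\theta}(z_{j\theta})$, where
\[
U_{j\theta}(z)=\tfrac12b_{j\theta}z^2+2\Lambda z^4-\rho z .
\]
A maximizer exists by (\ref{sand}). Its coordinates are nonnegative because $\varphi$ is even in each of them. Stationarity reads $z(b+8\Lambda z^2-A)=\rho$, which implies
\begin{equation}
\frac\rho{2+8\Lambda}\le z_{j\theta}\le1,\qquad A_{j\theta}\le b_{j\theta}+8\Lambda z_{j\theta}^2. \label{stat}
\end{equation}
Comparing with $z=0$ and using (\ref{sand}), we also get
\begin{equation}
\Av\sum_\theta(\Lambda z_{j\theta}^2)^2\le\omega,\qquad\omega=\Lambda(D+3\gamma+\rho\Theta). \label{om}
\end{equation}

For this choice the measure $\tilde G$ still has a small cost:
\begin{equation}
\frac{\E\,S(\tilde G|G^{\otimes n})}{NM}=\Av\sum_\theta z_{j\theta}^2A_{j\theta}+\frac{nf(u)-\varphi(z)}N\le\frac{2(\Theta\omega)^{1/2}+\omega}\Lambda. \label{cheap}
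\end{equation}
We apply (\ref{rigid}) to its $l$-th marginal and compute $\E\la g_{jp}(\sigma^l)\ra$ by integration by parts. For $p\in\mathcal P$ this gives
\begin{equation}
\Av\Big(\sum_m\big[(Q_j^{lm})^p-\E\la\mathbf q_j(\sigma^l,\tau^m)^p\ra\big]-\chi_{jp}\Big)^2\le\frac8{w_p^2}\big((\Theta\omega)^{1/2}+\omega\big). \label{sum}
\end{equation}

The same choice enforces the Ghirlanda--Guerra identities \cite{GG} in most cells. Maximality gives $\varphi(z+v)\le\varphi(z)+\sum(zAv+49\Lambda v^2)$ when all $|v_{j\theta}|\le1$. Fix $\theta$, omit it from the notation, and take $\lambda=M^{-1/4}$. By Jensen's inequality,
\[
\lambda\sum_j\la|y_j-Mz_jA_j|\ra\le\log\sum_{v\in\{\pm\lambda\}^N}e^{-M\sum_jz_jA_jv_j}\,\frac{Z_{\mathcal Q}(z+v)}{Z_{\mathcal Q}(z)} .
\]
Bound the sum by $2^N$ times its largest term and use Gaussian concentration again. The mean of the right side is at most $N\log2+49\Lambda\lambda^2NM+O(NM^{1/2})$. So the numbers $e_j=z_j^{-1}\E\la|y_j/M-z_jA_j|\ra$ satisfy $\Av e_j=O(M^{-1/4})$ at fixed $\Theta,K,\rho$, uniformly in $N$.

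Let $\bs_1,\bs_2,\dots$ be independent samples of $\tilde G$, and let $\Psi$ be a function of the first $r$ of them with $|\Psi|\le1$. Integrating $\E\la\Psi\,y_j(\bs_1)\ra$ by parts, we find
\begin{equation}
\Big|r\,\E\la\Psi\,\xi_j(\bs_1,\bs_{r+1})\ra-\E\la\Psi\ra\,\E\la\xi_j(\bs_1,\bs_2)\ra-\sum_{r'=2}^r\E\la\Psi\,\xi_j(\bs_1,\bs_{r'})\ra\Big|\le e_j. \label{GG}
\end{equation}

We now pass to the limit. For each $\Theta$ choose $K$, then $\rho$, then a large $M$ in our subsequence, so that $\omega\le\Theta^{-2}$ and $\Av e_{j\theta}\le\Theta^{-1}$ for all $\theta\le\Theta$. The assumption on $\gamma$ allows this. As $\Theta\to\infty$, the errors in (\ref{stat}), (\ref{sum}) and (\ref{GG}) form a countable list of nonnegative quantities whose cell averages vanish. The bad cells have density at least $\zeta$. Markov's inequality and a diagonal argument therefore select one bad cell in each system so that every error tends to zero there. Along a further subsequence, $(P_j,Q_j)$ converges to some $(P,Q)\in\mathcal B$, and the overlaps of $\bs_1,\bs_2,\dots$ in that cell converge in law.

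Here we use Panchenko's synchronization theorem (\cite{PP}, Theorem 3; \cite{PV}, Section 5). It concerns an infinite array of bounded square blocks $\mathcal R_{rr'}$ that is positive semidefinite, has constant diagonal blocks, and is invariant in law under relabeling of the samples. Suppose that (\ref{GG}) holds without error whenever $\xi$ is a bounded function of finitely many quadratic forms of Hadamard powers of the block. Then almost surely $\mathcal R_{12}=\Phi(\operatorname{tr}\mathcal R_{12})$, where $\Phi$ is a deterministic nondecreasing map into the symmetric positive semidefinite matrices.

We take as block the direct sum, over the sites of the cell, of the matrices $(q_i(\sigma_r^l,\sigma_{r'}^m))_{l,m}$. In the limit the identities hold for polynomials in the quadratic forms, and hence for bounded measurable functions of them. Composing $\Phi$ with the quantile function of the trace gives a path $\pi$, for which $L^{lm}$ is the limiting law of $\mathbf q_j(\sigma^l,\tau^m)$.

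By (\ref{sum}), the two sides of (\ref{I}) have the same moments of degree at least two. Their difference is thus concentrated at the origin, and it vanishes because both sides have mass $n$. For simple $\theta$, (\ref{stat}) becomes $\int\mathbf q^pdL^{ll}\ge\int\mathbf q^pdP$. With (\ref{I}) this gives
\[
\sum_{m\ne l}\int\mathbf q^p\,dL^{lm}\le\sum_{m\ne l}(Q^{lm})^p\qquad(|p|\ge2).
\]
The same inequality follows for the function $q_i^2e^{\lambda q_i}$ with $\lambda>0$, and letting $\lambda\to\infty$ gives (\ref{II}). So $(P,Q)\in\mathcal B$ is admissible. This contradiction proves the first part of the Proposition.

For the second part we repeat the construction with $n=3$. By (\ref{cheap}), the law of $(\sigma^l,\sigma^m,\tau^l)$ under $\tilde G^{\otimes2}$ has mean relative entropy $o(NM)$ with respect to $G^{\otimes3}$. The first part applies to this law. Hence the mean distance from the admissible set of the pair formed by $P_j$ and this triangle has a vanishing cell average. We add these distances to the list of errors before selecting the bad cell. The limit is then strongly admissible, and the proof is complete.

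It remains to read off what admissibility means. Let $n=2$ and write $Q$ for $Q^{12}$. We claim that, in the componentwise order,
\begin{equation}
P(\mathbf q\le Q\ \text{or}\ \mathbf q\ge Q)=1,\qquad\text{and}\qquad Q_i<0\ \Longrightarrow\ P(q_i<|Q_i|)=0. \label{two}
\end{equation}
By (\ref{I}) we have $L^{11}=L^{22}$. Monotonicity gives $\pi^{11}=\pi^{22}$ a.e., and then $|\pi_i^{12}|\le\pi_i^{11}$. If $L^{11}$ has no atom at $Q$, then (\ref{I}) forces $L^{12}=\delta_Q$ and $P=L^{11}$. In this case $q_i\ge|Q_i|$ for all $i$, $P$-almost surely. If $L^{11}$ has an atom at $Q$, then $Q\ge0$ and all values of $\pi^{11}$ are comparable with $Q$, while $\pi^{12}\le Q$ by (\ref{II}). Since $P\le L^{11}+L^{12}$, the claim follows.

Now let $n=3$, keep a single site, and label the replicas so that $Q^{12}=\alpha\ge Q^{23}=\alpha'\ge Q^{13}=\alpha''$. We claim that a strongly admissible pair satisfies
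\begin{equation}
\alpha'=\alpha''\qquad\text{or}\qquad x_*\equiv P(q\le\alpha)=0. \label{three}
\end{equation}
Suppose that $\alpha'>\alpha''$ and $x_*>0$. If $\alpha<0$, the two atoms in (\ref{I}) exhaust the off-diagonal laws, so $P=L^{11}$ and $x_*=0$. Hence $\alpha\ge0$, and by (\ref{II}) no off-diagonal entry of $\pi$ exceeds $\alpha$. By (\ref{I}), each $L^{ll}$ equals $P$ on $(\alpha,1]$. So the three diagonal entries are at most $\alpha$ on $(0,x_*)$, while on $(x_*,1)$ they exceed $\alpha$ and coincide a.e.

We show that $\pi^{12}<\alpha$ on $(0,x_*)$. Otherwise, at some $x<x_*$ we have $\pi^{11}=\pi^{22}=\pi^{12}=\alpha$. The function $\pi^{11}+\pi^{22}-2\pi^{12}$ is nonnegative and nondecreasing, so it vanishes on $(0,x]$, and there the first two rows of $\pi$ coincide. On $[x,x_*)$ both $\pi^{11}$ and $\pi^{22}$ equal $\alpha$. Thus $L^{11}=L^{22}$, and subtracting (\ref{I}) for $l=2$ from (\ref{I}) for $l=1$ gives
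\[
L^{13}-L^{23}=\delta_{\alpha''}-\delta_{\alpha'} .
\]
This forces $\pi^{13}=\alpha''$ and $\pi^{23}=\alpha'$ a.e., which contradicts the coincidence of the rows on $(0,x]$. It follows also that $\alpha>0$, since $\alpha=0$ would give $\pi^{12}=0$ on $(0,x_*)$.

If $\alpha'=\alpha$, the same argument gives $\pi^{23}<\alpha$ on $(0,x_*)$. For $l=2$ the left side of (\ref{I}) then has mass at most $x_*+2(1-x_*)<2$ at $\alpha$, while the right side has mass at least 2. This case is therefore excluded by admissibility alone.

If $\alpha'<\alpha$, then (\ref{II}) for $l=3$ gives $\pi^{13}<\alpha$. For $l=1$ the left side of (\ref{I}) needs mass at least one at $\alpha$, and $L^{12}$ supplies at most $1-x_*$. So $\pi^{11}=\alpha$ a.e.\ on $(0,x_*)$. For almost every such $x$, strong admissibility makes the triangle $\alpha,\alpha,\pi^{12}(x)$ admissible with the same $P$. This is the case just excluded, so (\ref{three}) is proved.

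Results (B) and (C) follow. A violation of (\ref{B}) puts $(P_j,Q_j)$ in the closed set where $P(q_i\le Q_i-\eta,\ q_k\ge Q_k+\eta)\ge\eta$. A violation of (C) puts it in the closed set where $\alpha'-\alpha''\ge\eta$ and $P(q_i\le\alpha)\ge\eta$. By (\ref{two}) and (\ref{three}) the Proposition applies to both sets. If $M_0$ and $F_0$ did not exist, (\ref{chain}) would provide a sequence of systems contradicting it.

The same argument answers the mean field question of \cite{T,PV} for generic models in zero field. Take $N=\kappa=1$ and $H=0$ in (\ref{G}), and let the sum run over all $p\ge2$. This is the mixed $p$-spin model with $M$ Ising spins. No tuning of the amplitudes is needed.

\medskip\noindent
(D) \emph{Let $u_p>0$ for all $p\ge2$ and $\sum_p2^pu_p^2<\infty$. For every $\eta>0$ there is $c>0$ such that, for large $M$,}
\begin{equation}
\E\,G^{\otimes3}\Big\{q(\sigma^1,\sigma^3)\le\min\big(q(\sigma^1,\sigma^2),q(\sigma^2,\sigma^3)\big)-\eta\Big\}\le e^{-cM}. \label{D}
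\end{equation}

We use two known facts. The free energy $f$ converges to a convex limit with partial derivatives $u_p(1-\int q^pd\mu)$, where $\mu$ is the Parisi measure \cite{PB}. The support of $\mu$ contains the origin \cite{AC}. By convexity the derivatives of $f$ converge, so the overlap law $P$ tends to $\mu$. These derivatives are bounded, so only $|v|=O(1/K)$ matters in (\ref{smooth}). Differentiability of the limit then gives $\limsup_M\gamma=o(1/K)$. The Proposition applies, because its proof uses neither the physical fields with $|p|=1$, nor the cutoff $|p|\le M$, nor the smallness of $\epsilon$.

Let $\mathcal E$ be the event in (\ref{D}). By Gaussian concentration it is enough to show that $\limsup M^{-1}\E\log G^{\otimes3}(\mathcal E)<0$. If this fails, the conditioned law $\nu=G^{\otimes3}(\cdot\,|\mathcal E)$ has mean relative entropy $o(M)$ along a subsequence. Apply the Proposition to its two-replica marginals. Since $0\in\operatorname{supp}\mu$, the second part of (\ref{two}) shows that all three overlaps exceed $-\eta/2$ with probability tending to one. On $\mathcal E$ we then have $\alpha'-\alpha''\ge\eta$ and $\alpha\ge\eta/2$, so $P(q\le\alpha)$ stays bounded away from zero. This contradicts the Proposition and (\ref{three}).

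It was also suggested in \cite{P} that the local overlap distribution does not feel the boundary conditions. Replace $H$ by $H'$ with $\|H-H'\|_\infty=o(N)$, keeping the same regular amplitudes. The new Gibbs measure has relative entropy at most $2\beta M\|H-H'\|_\infty$ with respect to $G$. By (\ref{chi}) and (\ref{rigid}), every moment of $P_j$ changes by $o(1)$ in mean square over the cells.

In conclusion, for weakly coupled clones the local fluctuation dissipation relation, the equality of the effective temperatures and ultrametricity in time all follow from the relaxation of the free energy density. In finite dimensions this relaxation is itself a theorem, eq.~(\ref{relax}). We assumed no scaling form for aging, no separation of time scales and no exchange of limits.

The scope of the results should be kept in mind. Statements (A)--(C) concern most cells of the coupled system, at an arbitrarily small but fixed $\epsilon$ and with regular amplitudes, which may depend on the sample. Transferring them to $\epsilon=0$ would still require stochastic stability. They are unconditional when $\log t\gg M$, where the correlation may fluctuate and $X_i$ has the meaning (\ref{X}). The bounds in terms of $F$ are uniform in $M$, so they also apply when $M\to\infty$ first, but $F(t)\to0$ is then a hypothesis. We have no estimate of $M_0$, and we do not decide whether $x_i$ is nontrivial in the three dimensional Edwards--Anderson model.

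\end{document}
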